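\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\undH}{\underline{\mathbf{H}}}
\newcommand{\SB}[2]{{}^{#1}\mathbb{S}Bim^{#2}}
\newcommand{\HR}{\mathrm{HR}}
\newcommand{\es}{\emptyset}
\DeclareMathOperator{\Hom}{Hom}
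\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Two-sided Singular Rouquier Complexes\\ and Relative Hodge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach Rouquier complexes to double cosets of finite parabolic subgroups in an arbitrary Coxeter group. We show that they are $\Delta$-split and satisfy a vanishing formula, that those attached to ribbons are invertible and satisfy the braid relations, and we bound their perverse amplitude. As an application, we prove the relative hard Lefschetz theorem and the relative Hodge--Riemann relations for any product of indecomposable singular Soergel bimodules, on the whole ample cone. For ordinary Soergel bimodules this proves a conjecture of Elias and Williamson.
\end{abstract}

\section{Introduction}

Let $G$ be a complex reductive group with Weyl group $W$, and let $P_I$ and $P_J$ be two standard parabolic subgroups. The orbits of $P_I$ on $G/P_J$ are indexed by the double cosets $p\in W_I\backslash W/W_J$. Williamson \cite{W4} constructed an algebraic counterpart of the equivariant parity sheaves on this space, the category $\SB IJ$ of singular Soergel bimodules. Its objects are graded $(R^I,R^J)$-bimodules, where $R=\Sym(\frh^*)$ and $R^I$ is the ring of $W_I$-invariants. It is defined for every Coxeter group $W$, provided that $W_I$ and $W_J$ are finite. As $I$ and $J$ vary, these categories form a $2$-category.

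In geometry every orbit carries a standard and a costandard sheaf. When $I=J=\es$ their role is played by Rouquier's complexes $F_x$ and $E_x$ \cite{Ro}, the images of the positive and of the negative lift of $x\in W$ to the braid group. Indeed, Libedinsky and Williamson \cite{LW} proved that $\Hom(F_x,E_y[i])$ vanishes unless $x=y$ and $i=0$. Patimo \cite{Pat} extended this formula to the one-sided case, where $I=\es$ and $J$ is arbitrary. His complexes are the minimal complexes of the restrictions of $F_x$ and $E_x$.

When both sides are singular the orbits are in general not affine spaces, and the restriction of $F_x$ may decompose. We therefore construct complexes $F_p$ and $E_p$ directly, as resolutions of standard bimodules. Our main result on these complexes (Theorems \ref{exist} and \ref{vanish}) extends the theorem of Libedinsky--Williamson and Patimo to the whole $2$-category: for all $p,q\in W_I\backslash W/W_J$ we have
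\[
\Hom^\bullet(F_p,E_q[i])\cong\begin{cases}R^{K_p}&\text{if }p=q\text{ and }i=0,\\0&\text{otherwise.}\end{cases}
\]
Here $K_p=I\cap p_-Jp_-^{-1}$, and $p_-$ is the minimal element of $p$. For $I=\es$ our complexes are those of \cite{Pat}. We draw three consequences.

\begin{itemize}
\item Two-sided complexes can be multiplied with each other. If $p_-Jp_-^{-1}=I$, then $F_p$ is invertible, and these invertible complexes satisfy all the relations that hold between the corresponding braids (Theorem \ref{braid}). In type $A$ an action of this kind is known: it is given by the Rickard complexes of \cite{CR}, see \cite[Proposition 2.25]{HRW}.

\item Over the real numbers, one-sided Rouquier complexes are perverse \cite{EW1,Pat}. This fails for double cosets. We show that the perverse amplitude of $F_p$ is at most $\min(\ell(w_I),\ell(w_J))-\ell(w_{K_p})$, and that this bound is attained for projective spaces (Theorem \ref{amplitude} and Example \ref{proj}).

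\item The principal application is to Hodge theory. Let $B_1,\dots,B_m$ be composable self-dual indecomposable singular Soergel bimodules, and insert an ample weight in each gap of $B_1\otimes\dots\otimes B_m$. We prove that the sum of these operators satisfies relative hard Lefschetz and the relative Hodge--Riemann relations. We also prove the global version of this statement (Theorem \ref{hodge}).

For arbitrary Coxeter groups, the global statement was known for one ordinary or one-sided bimodule \cite{EW1,Pat}, and the relative statement for two ordinary bimodules \cite{EW2}. The inductions in \cite{EW1,EW2} also cover certain products with one more factor $B_s$. The relative statement for $m$ ordinary bimodules is \cite[Conjecture 3.4]{EW2}. It is left open there even for Bott--Samelson bimodules, and we know of no later proof. (When a flag variety exists, such statements follow from geometry; see the introduction of \cite{EW2}.)
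\end{itemize}

For two factors we adapt the weak Lefschetz and limit arguments of \cite{EW1,EW2}. The passage to more factors rests on a theorem of Kashiwara and Kawai \cite{KK}, recently used in other contexts in \cite{LS,LZ}: the connected components of the locus where the Hodge--Riemann relations hold are convex. We use it to reduce everything to three factors, of which the middle one is an induction or a restriction bimodule. Such a product is a product of two \emph{singular} bimodules. Thus singular bimodules enter our proof even when all the $B_i$ are ordinary.

\section{Double Cosets and the Hecke Algebra}

Let $(W,S)$ be a Coxeter system with $S$ finite, with length function $\ell$ and Bruhat order $\le$. A subset $I\subseteq S$ is \emph{finitary} if $W_I$ is finite. In this case $w_I$ is the longest element of $W_I$, and we put
\[\ell(I):=\ell(w_I),\qquad \pi(I):=\sum_{w\in W_I}v^{\ell(I)-2\ell(w)}.\]
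The subsets $I,J,K$ below are always finitary.

A double coset $p\in W_I\backslash W/W_J$ has a minimal element $p_-$ and a maximal element $p_+$. We write $p\le q$ if $p_-\le q_-$. Let $K_p:=I\cap p_-Jp_-^{-1}$. By \cite[\S2.1]{W4} we have
\[d(p):=\ell(p_+)-\ell(J)=\ell(p_-)+\ell(I)-\ell(K_p).\]
For a Weyl group, $d(p)$ is the dimension of the corresponding orbit in $G/P_J$.

Let $\{\undH_x\}$ be the Kazhdan--Lusztig basis of the Hecke algebra $\calH$ over $\bbZ[v,v^{-1}]$. For $p\in W_I\backslash W/W_J$ and $q\in W_J\backslash W/W_K$ we can write
\begin{equation}\label{schur}
\frac1{\pi(J)}\undH_{p_+}\undH_{q_+}=\sum_{r\in W_I\backslash W/W_K}\mu_{p,q}^r\,\undH_{r_+}.
\end{equation}
The Laurent polynomials $\mu_{p,q}^r$ are the structure constants of the \emph{Schur algebroid} \cite[\S2.3]{W4}.

\section{Two-sided Singular Soergel Bimodules}

We work under the hypotheses of \cite{W4}. Thus $\bbK$ is an infinite field of characteristic $\neq2$, $\frh$ is a reflection faithful representation of $W$, and $R=\Sym(\frh^*)$ with $\frh^*$ in degree $2$. For every finitary $I$ we assume that $R\cong\bigoplus_{w\in W_I}R^I(-2\ell(w))$ as an $R^I$-module; this is automatic in characteristic $0$. Here $M(1)^i=M^{i+1}$. We write $\Hom$ for maps of degree $0$, and put $\Hom^i(M,N)=\Hom(M,N(i))$ and $\Hom^\bullet=\bigoplus_i\Hom^i$. Tensor products of bimodules are denoted by juxtaposition.

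If one of $I,J$ contains the other, we define an $(R^I,R^J)$-bimodule
\[\theta_{I,J}:=\begin{cases}R^I&\text{if }I\subseteq J,\\ R^J(\ell(I)-\ell(J))&\text{if }I\supseteq J.\end{cases}\]
Up to shift, tensoring with $\theta_{I,J}$ on either side is induction or restriction along a Frobenius extension. Hence both of its adjoints are shifts of tensoring with $\theta_{J,I}$.

\begin{definition}
The category $\SB IJ$ consists of the finite direct sums of shifts of direct summands of the products $\theta_{I,I_1}\theta_{I_1,I_2}\cdots\theta_{I_k,J}$.
\end{definition}

The \emph{standard bimodule} $R_p$ is the ring $R^{K_p}$, on which $f\in R^I$ acts on the left as $f$ and $g\in R^J$ acts on the right as $p_-(g)$. Let $Gr(p)$ be the image of $\{(p_-\lambda,\lambda)\mid\lambda\in\frh\}$ in $\frh/W_I\times\frh/W_J$. Every non-zero element of $R_p$ has support $Gr(p)$, and $\End^\bullet(R_p)=R^{K_p}$ \cite[\S4]{W4}. We put
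\[\Delta_p:=R_p(d(p)-2\ell(p_-)),\qquad\nabla_p:=R_p(d(p)).\]

For a set $C$ of double cosets, $\Gamma_CM$ is the submodule of elements supported on $\bigcup_{p\in C}Gr(p)$. We abbreviate $\Gamma_{\ge p/>p}M=\Gamma_{\ge p}M/\Gamma_{>p}M$, and similarly for $\Gamma_{\le p/<p}$. Let $p_1,p_2,\dots$ be an enumeration of the double cosets refining the Bruhat order, and let $\Gamma_{\ge i}=\Gamma_{\{p_j\mid j\ge i\}}$. A bimodule $M$ \emph{has a $\Delta$-flag} if the $\Gamma_{\ge i}M$ form a finite exhaustive filtration whose $i$-th subquotient is a finite sum of shifts of $R_{p_i}$. This does not depend on the enumeration, and the $i$-th subquotient is naturally isomorphic to $\Gamma_{\ge p_i/>p_i}M$ \cite[Lemma 6.3.2]{W4}. The bimodules $\Gamma_{\ge i}M$ and $M/\Gamma_{\ge i}M$ then have $\Delta$-flags, with the evident subquotients. One defines $\nabla$-flags in the same way, using $\Gamma_{\le i}$.

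\begin{theorem}[{\cite[Theorems 1, 3, 7.4.1 and 7.4.2]{W4}}]\label{SW}
\leavevmode
\begin{enumerate}[i)]
\item The category $\SB IJ$ is Krull--Schmidt, and its objects have $\Delta$-flags and $\nabla$-flags.
\item Up to shift there is one indecomposable object $B_p$ for each double coset $p$, and it is supported on $\{\le p\}$. It can be normalized so that
\[\theta_{\es,I}B_p\theta_{J,\es}\cong B_{p_+},\qquad\Gamma_pB_p\cong\Delta_p,\qquad\Gamma_{\le p/<p}B_p\cong\nabla_p,\]
where $B_{p_+}$ is the ordinary self-dual indecomposable Soergel bimodule.
\item Let $B\in\SB IJ$. If $M$ has a $\Delta$-flag, the graded dimension of $\Hom^\bullet(M,B)$ is the sum over $q$ of the graded dimensions of $\Hom^\bullet(\Gamma_{\ge q/>q}M,B)$. The same holds for $\Hom^\bullet(B,M)$ and $\Gamma_{\le q/<q}M$ if $M$ has a $\nabla$-flag.
\end{enumerate}
\end{theorem}

Our $B_p$ is Williamson's bimodule shifted by $(-\ell(J))$, in accordance with \cite{Pat}. Part iii) is the only consequence of the Hom formula that we need.

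\section{Singular Rouquier Complexes for Double Cosets}

We write ${}^iF$ for the term of a complex $F$ in homological degree $i$, and $\Hom_\calK$ for morphisms in the bounded homotopy category of graded $(R^I,R^J)$-bimodules. A bounded complex over $\SB IJ$ is \emph{minimal} if it has no non-zero contractible summand. Equivalently, no component of the differential between indecomposable summands is invertible. Every complex is the sum of a contractible complex and a minimal one, and homotopy equivalent minimal complexes are isomorphic (cf.\ \cite[\S6.1]{EW1}). In particular $\calK^b(\SB IJ)$ is Krull--Schmidt.

\subsection{Standard Bimodules have \texorpdfstring{$\Delta$}{Delta}-split Resolutions}

Let $f$ be a morphism between bounded complexes whose terms have $\Delta$-flags. We call $f$ a \emph{$\Delta$-equivalence} if $\Gamma_{\ge q/>q}f$ is a quasi-isomorphism for every $q$. We define $\nabla$-equivalences similarly. The first lemma is proved as in \cite[\S3]{LW}.

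\begin{lemma}\label{orth}
Let $G\in\calK^b(\SB IJ)$. A $\Delta$-equivalence induces an isomorphism on $\Hom_\calK(-,G)$, and a $\nabla$-equivalence induces an isomorphism on $\Hom_\calK(G,-)$.
\end{lemma}
\begin{proof}
Let $A$ be the cone of a $\Delta$-equivalence. Using the stupid filtration of $G$, it suffices to show that $\Hom^\bullet(A,B)$ is acyclic for $B\in\SB IJ$. Each $\Gamma_{\ge q/>q}A$ is a bounded acyclic complex of free $R^{K_q}$-modules, so it is contractible. The sequence of complexes
\[0\to\Hom^\bullet(\Gamma_{\ge p_i/>p_i}A,B)\to\Hom^\bullet(\Gamma_{\ge i}A,B)\to\Hom^\bullet(\Gamma_{\ge i+1}A,B)\to0\]
is left exact, hence exact by counting dimensions with Theorem \ref{SW} iii). We conclude by descending induction on $i$. The second statement is dual.
\end{proof}

\begin{theorem}\label{exist}
Let $p\in W_I\backslash W/W_J$. Up to isomorphism there are unique minimal complexes $F_p$ and $E_p$ over $\SB IJ$ such that, in the homotopy category,
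\[\Gamma_{\ge q/>q}F_p\cong\begin{cases}\Delta_p&\text{if }q=p,\\0&\text{if }q\ne p,\end{cases}\qquad
\Gamma_{\le q/<q}E_p\cong\begin{cases}\nabla_p&\text{if }q=p,\\0&\text{if }q\ne p.\end{cases}\]
There is a $\Delta$-equivalence $\Delta_p\to F_p$ and a $\nabla$-equivalence $E_p\to\nabla_p$. The complex $F_p$ lies in degrees $\ge0$, the complex $E_p$ lies in degrees $\le0$, and ${}^0F_p={}^0E_p=B_p$. All the other terms are sums of shifts of bimodules $B_q$ with $q<p$.
\end{theorem}
\begin{proof}
We treat $F_p$; for $E_p$ one reverses the arrows. The construction imitates that of tilting coresolutions over a quasi-hereditary algebra \cite{Rin}.

Let $C$ be a finite downward closed set of double cosets, and let $M$ be a bimodule with a $\Delta$-flag supported on $C$. We claim that there is a $\Delta$-equivalence $M\to F(M)$, where $F(M)$ is a bounded complex in degrees $\ge0$ made of shifts of the $B_q$ with $q\in C$. We use induction on $|C|$, the empty case being trivial. Let $p$ be maximal in $C$.

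First let $M=\Delta_p$. The bimodule $N=B_p/\Delta_p$ has a $\Delta$-flag supported on $\{<p\}$, so $F(N)$ exists. We obtain $\Delta$-equivalences
\begin{equation}\label{constr}
\Delta_p\to[B_p\to N]\to[B_p\to{}^0F(N)\to{}^1F(N)\to\cdots]=:F(\Delta_p),
\end{equation}
where $B_p$ is in degree $0$.

For general $M$, the submodule $M'=\Gamma_pM$ is a sum of shifts of $\Delta_p$, and $M''=M/M'$ is supported on $C\setminus\{p\}$. Thus $F(M')$ and $F(M'')$ exist. Let $Q$ be the cone of $M'\to M$. The composite $Q\to M''\to F(M'')$ is a $\Delta$-equivalence. By Lemma \ref{orth}, the map $Q\to M'[1]\to F(M')[1]$ factors up to homotopy through a map $u:F(M'')\to F(M')[1]$. Put $F(M)=\mathrm{cone}(u)[-1]$. We get a morphism from the triangle $M'\to M\to Q$ to the triangle $F(M')\to F(M)\to F(M'')$. The functors $\Gamma_{\ge q/>q}$ are additive, so they preserve distinguished triangles, and $M\to F(M)$ is a $\Delta$-equivalence by the five lemma. This proves the claim.

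The minimal complex $F_p$ of the complex $F(\Delta_p)$ in \eqref{constr} has all the stated properties.

Now let $F$ be any minimal complex with the prescribed subquotients. Let $q$ be maximal such that a shift of $B_q$ occurs in $F$. A degree $0$ endomorphism of $B_q$ which is non-zero on $\Gamma_qB_q$ is not nilpotent, hence is invertible. Therefore $\Gamma_{\ge q/>q}F=\Gamma_qF$ is a non-zero minimal complex of free $R^{K_q}$-modules. This forces $q=p$ and $\Gamma_pF\cong\Delta_p$. The inclusion $\Delta_p\to F$ is then a $\Delta$-equivalence. By Lemma \ref{orth}, both $F$ and $F_p$ represent the functor $\Hom_\calK(\Delta_p,-)$ on $\calK^b(\SB IJ)$, so they are isomorphic.
\end{proof}

We call $F_p$ and $E_p$ the \emph{singular Rouquier complexes} of $p$.

\begin{theorem}\label{vanish}
For all $p,q\in W_I\backslash W/W_J$ and $i\in\bbZ$ we have
\[\Hom^\bullet_\calK(F_p,E_q[i])\cong\begin{cases}R^{K_p}&\text{if }p=q\text{ and }i=0,\\0&\text{otherwise.}\end{cases}\]
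\end{theorem}
\begin{proof}
Lemma \ref{orth} gives
\[\Hom^\bullet_\calK(\Delta_p,E_q[i])\cong\Hom^\bullet_\calK(F_p,E_q[i])\cong\Hom^\bullet_\calK(F_p,\nabla_q[i]).\]
The terms of $E_q$ are supported on $\{\le q\}$, so the left side vanishes unless $p\le q$. Likewise the right side vanishes unless $q\le p$. If $p=q$, the only term of $E_p$ receiving a non-zero map from $\Delta_p$ is ${}^0E_p=B_p$, and $\Hom^\bullet(\Delta_p,B_p)=\Hom^\bullet(\Delta_p,\Gamma_pB_p)\cong R^{K_p}$.
\end{proof}

\subsection{Singular Rouquier Complexes and the Braid Group}

Let $B_s=R\otimes_{R^s}R(1)$ and let $m_s:B_s\to R(1)$ be the multiplication. Rouquier \cite{Ro} attaches to every element $\beta$ of the braid group a complex $F_\beta$, so that $F_{\beta\beta'}\cong F_\beta F_{\beta'}$ and the generator $s$ goes to $F_s=[B_s\xrightarrow{m_s}R(1)]$. By \cite[Proposition 3.7]{LW} and its dual, the minimal complexes of the positive and of the negative lift of $x\in W$ satisfy the conditions of Theorem \ref{exist} for $I=J=\es$. So they are our $F_x$ and $E_x$.

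\begin{lemma}\label{restrict}
Let $p\in W_I\backslash W/W_J$ and $x=p_-$. In the homotopy category we have:
\begin{enumerate}[i)]
\item $\theta_{I,\es}F_x\theta_{\es,J}\cong\bigoplus_{w\in W_{K_p}}F_p(\ell(K_p)-2\ell(w))$;
\item if $K_p=I$, then $\theta_{\es,I}F_p\cong F_x\theta_{\es,J}$ and $\theta_{\es,I}E_p\cong E_x\theta_{\es,J}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that $F\in\calK^b(\SB IJ)$ \emph{represents} a bimodule $M$ if $\Hom_\calK(F,-)\cong\Hom_\calK(M,-)$ on $\calK^b(\SB IJ)$. This determines $F$ up to isomorphism. The relation is preserved by tensoring with any $\theta$ on either side, because the right adjoint of this functor preserves singular Soergel bimodules. By Lemma \ref{orth}, $F_p$ represents $\Delta_p$.

Since $R$ is free over $R^{K_p}$, we have
\[\theta_{I,\es}\Delta_x\theta_{\es,J}\cong\bigoplus_{w\in W_{K_p}}R_p(\ell(I)-\ell(x)-2\ell(w))=\bigoplus_{w\in W_{K_p}}\Delta_p(\ell(K_p)-2\ell(w)).\]
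This gives i). If $K_p=I$, then $d(p)=\ell(x)$ and $\theta_{\es,I}R_p\cong R_x\theta_{\es,J}$. This gives ii) for $F_p$. For $E_p$ one argues in the same way with $\Hom_\calK(-,\nabla_p)$ and left adjoints.
\end{proof}

For $I=\es$ the lemma shows that $F_p$ and $E_p$ are the complexes $F_x^J$ and $E_x^J$ of \cite{Pat}. Hence Theorem \ref{vanish} contains the vanishing formula proved there.

We call $p\in W_I\backslash W/W_J$ a \emph{ribbon} if $p_-Jp_-^{-1}=I$. In this case $p^{-1}\in W_J\backslash W/W_I$ is also a ribbon.

\begin{theorem}\label{braid}
For $1\le i\le k$ let $p_i\in W_{I_{i-1}}\backslash W/W_{I_i}$ be a ribbon, and let $G_i$ be $F_{p_i}$ or $E_{p_i}$. Accordingly, let $\beta_i$ be the positive or the negative lift of $(p_i)_-$ to the braid group. Up to homotopy equivalence, $G_1\cdots G_k$ depends only on $I_0$, $I_k$ and the braid $\beta=\beta_1\cdots\beta_k$. In particular, if $p$ is a ribbon then $F_p$ is invertible, with inverse $E_{p^{-1}}$.
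\end{theorem}
\begin{proof}
Let $G=G_1\cdots G_k$. Applying Lemma \ref{restrict} ii) repeatedly, we get $\theta_{\es,I_0}G\cong F_\beta\theta_{\es,I_k}$. Hence
\[\bigoplus_{w\in W_{I_0}}G(\ell(I_0)-2\ell(w))\cong\theta_{I_0,\es}F_\beta\theta_{\es,I_k}.\]
By the Krull--Schmidt property, the isomorphism classes in $\calK^b(\SB{I_0}{I_k})$ embed in a free $\bbZ[v,v^{-1}]$-module. We can therefore cancel $\pi(I_0)$, and $G$ is determined by the right side. For the last statement, compare $F_pE_{p^{-1}}$ and $E_{p^{-1}}F_p$ with the empty product.
\end{proof}

\subsection{Soergel's Conjecture and the Perverse Amplitude}

In the rest of the paper $\bbK=\bbR$ and $\frh$ is the reflection faithful representation used in \cite[\S2.1]{EW2}, with linearly independent simple roots $\alpha_s$ and coroots $\alpha_s^\vee$. Soergel's conjecture holds for $\frh$ \cite{EW1}, and it gives
\begin{equation}\label{homvan}
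\Hom^i(B_p,B_q)=\begin{cases}0&\text{if }i<0,\text{ or if }i=0\text{ and }p\ne q,\\\bbR&\text{if }i=0\text{ and }p=q.\end{cases}
\end{equation}
Indeed, this holds for ordinary Soergel bimodules, and $\Hom^\bullet(B_p,B_q)$ embeds in $\Hom^\bullet(B_{p_+},B_{q_+})$. A bimodule is \emph{perverse} if it is a sum of bimodules $B_p$ without shifts.

Exchanging the left and the right action sends $B_p$ to $B_{p^{-1}}(\ell(I)-\ell(J))$, and hence $F_p$ to $F_{p^{-1}}(\ell(I)-\ell(J))$. We will use the following results of \cite[\S6]{EW1} and \cite[\S\S4.3--4.4]{Pat}, together with their mirror images. Let $p\in W/W_J$.
\begin{enumerate}
\item[(P1)] If $sp_+<p_+$, then $B_sB_p\cong B_p(1)\oplus B_p(-1)$. Otherwise $B_sB_p$ is perverse: it is the sum of $B_{sp}$ and of bimodules $B_q$ with $q<sp$.
\item[(P2)] The bimodule ${}^iF_p(-i)$ is perverse for every $i$.
\item[(P3)] Let ${}^p\calK^{\ge0}$ be the class of complexes homotopy equivalent to one whose $i$-th term is a sum of bimodules $B_q(j)$ with $j\le i$, for all $i$. Then $F_x\otimes(-)$ preserves ${}^p\calK^{\ge0}$ for every $x\in W$.
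\end{enumerate}

\begin{theorem}\label{amplitude}
Let $p\in W_I\backslash W/W_J$. If $B_q(j)$ is a summand of ${}^iF_p$, then
\[i\le j\le i+\min(\ell(I),\ell(J))-\ell(K_p).\]
In particular, $j=i$ whenever one of $I$ and $p_-Jp_-^{-1}$ contains the other.
\end{theorem}
\begin{proof}
We prove the lower bound by induction on $i$. It is clear for $i=0$. Let $i>0$ and let $u:{}^iF_p\to B_q(j)$ be the projection. Suppose that $u$ vanishes on the image of ${}^{i-1}F_p$. Then it defines an element of
\[\Hom_\calK(F_p,B_q(j)[-i])\cong\Hom_\calK(\Delta_p,B_q(j)[-i])=0.\]
So $u$ factors through the differential ${}^iF_p\to{}^{i+1}F_p$, which contradicts minimality. Hence some summand $B_r(j')$ of ${}^{i-1}F_p$ has a non-zero, non-invertible map to $B_q(j)$. By \eqref{homvan}, $j>j'\ge i-1$.

For the upper bound let $r\in W/W_J$. The bimodule $\theta_{\es,I}\theta_{I,\es}=B_{w_I}$ is a summand of a product of $\ell(I)$ bimodules $B_s$. By (P1), the summands of $B_{w_I}B_r$ have shift at most $\ell(I)$. The same then holds for $\theta_{I,\es}B_r$, since tensoring with $\theta_{\es,I}$ preserves perverse bimodules by Theorem \ref{SW} ii). By (P2), the $i$-th term of $\theta_{I,\es}F_{p_-W_J}$ has shifts at most $i+\ell(I)$. By Lemma \ref{restrict} i), the minimal complex $F_p(\ell(K_p))$ is a summand of this complex. Thus $j\le i+\ell(I)-\ell(K_p)$. Exchanging left and right gives the bound with $\ell(J)$.
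\end{proof}

\begin{example}\label{proj}
Let $W$ be of type $A_n$ and $I=J=S\setminus\{s_1\}$. There are two double cosets, $W_I$ and $p=W_Is_1W_I$. We have $B_p=R^I\otimes_{R^S}R^I(n)$. The quotient $B_p/\Delta_p$ is a sum of shifts of $R^I$; it is cyclic, and it surjects onto $R^I(n)$ by multiplication. Hence
\[F_p=[R^I\otimes_{R^S}R^I(n)\to R^I(n)].\]
Since $\ell(I)-\ell(K_p)=n-1$, the upper bound is attained. In particular $F_p$ is not perverse for $n\ge2$.
\end{example}

\section{Hodge Theory of Products of Singular Soergel Bimodules}

\subsection{Polarizations and Multiplicity Spaces}

To treat the relative and the global statement together, we allow the rightmost index to be a formal symbol $\infty$. We put $R^\infty=\bbR$ and let $\SB I\infty$ be the category of graded free left $R^I$-modules of finite rank. Up to shift its only indecomposable object is $R^I$, and \eqref{homvan} holds for it.

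For $B\in\SB IJ$ let $\bbD B=\Hom^\bullet_{R^I-}(B,R^I)$. A \emph{polarization} of $B$ is an isomorphism of bimodules $B\to\bbD B$ such that the associated form $\langle-,-\rangle:B\times B\to R^I$ is symmetric. All our bimodules are free as left modules, so $\bbD(BB')\cong(\bbD B)(\bbD B')$, and a product of polarized bimodules is polarized by
\[\langle b\otimes c,b'\otimes c'\rangle=\langle b\langle c,c'\rangle,b'\rangle.\]
This rule is associative, and adjoints satisfy $(f\otimes g)^*=f^*\otimes g^*$. These are the conventions of \cite{EW2} with left and right exchanged.

We polarize $\theta_{I,J}$ by $\langle f,g\rangle=fg$ if $I\subseteq J$, and by $\langle f,g\rangle=\partial_{w_Iw_J}(fg)$ if $I\supseteq J$, where $\partial_w$ is the Demazure operator. Then $\theta_{I,J}\theta_{J,K}=\theta_{I,K}$ isometrically if $I\subseteq J\subseteq K$ or $I\supseteq J\supseteq K$.

The \emph{ample cone} of $J$ is
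\[\calA_J:=\{\rho\in(\frh^*)^{W_J}\mid\rho(\alpha_s^\vee)>0\text{ for all }s\in S\setminus J\}.\]
It is non-empty, open and convex in $(\frh^*)^{W_J}$. The \emph{intersection form} of an ordinary bimodule $B_x$ is the polarization, unique up to a positive scalar, such that $\langle c,c\lambda^{\ell(x)}\rangle>0$ for $\lambda\in\calA_\es$ and $0\ne c\in B_x^{-\ell(x)}$ \cite[\S2.3]{EW2}.

The bimodule $\bbD B_p$ is indecomposable and $\theta_{\es,I}(\bbD B_p)\theta_{J,\es}\cong\bbD B_{p_+}\cong B_{p_+}$. So there is an isomorphism $B_p\cong\bbD B_p$, unique up to a scalar by \eqref{homvan}. It induces a non-zero multiple of the intersection form on $B_{p_+}$, and is therefore symmetric. We choose it so that this multiple is positive.

We call a polarized bimodule \emph{basic} if it is isometric to some $B_p$, and we put $d(B_p)=d(p)$. The module $R^I\in\SB I\infty$ with the form $fg$ is also called basic, and has $d=0$. Tensoring with $\theta_{\es,I'}$ and $\theta_{J',\es}$, we deduce from Theorem \ref{SW} ii):
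\begin{enumerate}
\item[(Ind)] For $I'\subseteq I$ and $J'\subseteq J$, the functors $\theta_{I',I}\otimes(-)$ and $(-)\otimes\theta_{J,J'}$ send non-isomorphic basic bimodules to non-isomorphic basic bimodules. The first preserves $d$, and the second increases it by $\ell(J)-\ell(J')$.
\end{enumerate}
The bimodules $\theta_{I,J}$ are basic, because $\partial_{w_K}(\lambda^{\ell(K)})>0$ for $\lambda\in\calA_\es$ and $K=I\cup J$.

For each $M\in\SB IJ$ choose a decomposition $M\cong\bigoplus_ZH_Z(M)\otimes_\bbR Z$, where $Z$ runs over the basic bimodules up to isomorphism and $H_Z(M)$ is a graded vector space. A homogeneous map $f:M\to M'$ is a sum of terms $u\otimes\varphi$, with $u:H_Z(M)\to H_{Z'}(M')$ homogeneous and $\varphi\in\Hom^j(Z,Z')$. By \eqref{homvan} we have $j\ge0$, and the terms with $j=0$ add up to $\bigoplus_ZH_Z(f)\otimes\mathrm{id}_Z$ for certain linear maps $H_Z(f)$. This makes $H_Z$ an additive functor, the \emph{multiplicity space} of \cite[\S2.2]{EW2}.

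Left and right multiplication by polynomials of positive degree induce zero on $H_Z(M)$. The polarization of $Z$ identifies $H_Z(\bbD M)$ with the dual of $H_Z(M)$. Hence a polarization of $M$ induces a non-degenerate symmetric form on $H_Z(M)$, and $H_Z$ preserves adjoints.

\begin{definition}
Let $V$ be a finite dimensional graded real vector space with a non-degenerate symmetric form such that $\langle V^i,V^j\rangle=0$ for $i+j\ne0$. Let $L$ be a self-adjoint operator of degree $2$. It satisfies \emph{hard Lefschetz} if $L^k:V^{-k}\to V^k$ is bijective for all $k\ge0$. It satisfies $\HR(n)$ if moreover $V$ is concentrated in degrees congruent to $n$ modulo $2$ and, for all $k\ge0$ of this parity, the form $\langle-,L^k-\rangle$ is $(-1)^{(n-k)/2}$-definite on $P^{-k}:=V^{-k}\cap\ker L^{k+1}$.
\end{definition}

\begin{theorem}[Hard Lefschetz and Hodge--Riemann for products]\label{hodge}
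Let $m\ge2$ and let $B_i\in\SB{I_{i-1}}{I_i}$ be basic for $1\le i\le m$, where $I_m=\infty$ is allowed. Let $\rho_i\in\calA_{I_i}$ for $1\le i<m$, and define $L$ on $B_1\cdots B_m$ by
\[L(b_1\otimes\dots\otimes b_m)=\sum_{i=1}^{m-1}b_1\otimes\dots\otimes b_i\rho_i\otimes\dots\otimes b_m.\]
Then, for every basic $Z\in\SB{I_0}{I_m}$, the operator $L$ satisfies $\HR(n)$ on $H_Z(B_1\cdots B_m)$, where $n=\sum_id(B_i)-d(Z)$.
\end{theorem}

We say that a sequence $(B_1,\dots,B_m)$ \emph{is Hodge} if the conclusion holds for all $\rho_i$ and all $Z$. The proof that every sequence is Hodge occupies the next four subsections.

\subsection{Convexity and the Hodge--Riemann Locus}

The results in this subsection are linear algebra, and we claim no novelty for them. Primitive subspaces vary continuously as long as hard Lefschetz holds, and the Lefschetz forms on them are non-degenerate. This gives:
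\begin{enumerate}
\item[(Lim)] $\HR(n)$ is an open condition on the pair consisting of the form and $L$. If a limit of pairs satisfying $\HR(n)$ has a non-degenerate form and satisfies hard Lefschetz, then it satisfies $\HR(n)$.
\end{enumerate}

Let $h$ act on $V^i$ by $i$. Hard Lefschetz means that $L$ lies in an $\mathfrak{sl}_2$-triple $(L,h,\Lambda)$. The operator $w=e^Le^{-\Lambda}e^L$ sends $L^jx/j!$ to $(-1)^jL^{k-j}x/(k-j)!$ for $x\in P^{-k}$. Hence, if $V$ has the parity of $n$, then $\HR(n)$ holds if and only if the symmetric form
\begin{equation}\label{metric}
g(x,y)=(-1)^{(n+\deg x)/2}\langle x,wy\rangle
\end{equation}
is positive definite.

\begin{lemma}\label{tensor}
Suppose that $L$ satisfies $\HR(n)$ on $V\ne0$. Then $L'$ satisfies $\HR(n')$ on $V'$ if and only if $L\otimes1+1\otimes L'$ satisfies $\HR(n+n')$ on $V\otimes V'$.
\end{lemma}
\begin{proof}
The form \eqref{metric} is multiplicative under tensor products, which gives one direction. For the converse, the parity condition is clear. Let $c\ne0$ be an element of $V$ of minimal degree $-e$, and let $0\ne x\in(V')^{-k}$ with $k\ge0$ and $(L')^{k+1}x=0$. Then $c\otimes x$ is primitive, and the value of the Lefschetz form on it is $\binom{e+k}{e}\langle c,L^ec\rangle\langle x,(L')^kx\rangle$. Thus $\langle x,(L')^kx\rangle$ is non-zero and has the required sign. In particular $(L')^k$ is injective on $(V')^{-k}$.
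\end{proof}

Now let a finite dimensional real vector space $\fra$ act linearly on $V$ by commuting self-adjoint operators of degree $2$. Fix bases of the $V^k$ and consider the polynomial on $\fra$
\[D(L):=\prod_{k\ge1}\det(L^k:V^{-k}\to V^k)^k.\]
It is non-zero exactly where hard Lefschetz holds. Let $U\subseteq\fra$ be the open set where $\HR(n)$ holds. The convexity in the next lemma is \cite[Proposition 1.2.2]{KK}. We include a proof, which is a form of Griffiths' curvature computation for Hodge bundles, since we also need the statement about $D$.

\begin{lemma}\label{convex}
Every connected component of $U$ is convex, and $\log|D|$ is concave on it.
\end{lemma}
\begin{proof}
Let $L\in U$ and $A\in\fra$. We first show that
\begin{equation}\label{first}
\frac{d}{dt}\Big|_{t=0}\log|D(L+tA)|=\sum_{k\ge1}k^2\tr\big((L^k)^{-1}L^{k-1}A\mid V^{-k}\big)=\tr(\Lambda A).
\end{equation}
The first equality holds because $A$ commutes with $L$. For the second, decompose $V$ into the isotypic components $V_r=\bigoplus_jL^jP^{-r}$. Only the diagonal blocks of $A$ contribute to the traces. The block on $V_r$ commutes with $L$ and has degree $2$, so it has the form $L^jx\mapsto L^{j+1}a_r(x)$ with $a_r\in\End(P^{-r})$. Its contributions to the two sides are $\tr(a_r)$ times $r^2+(r-2)^2+\cdots$ and $\tr(a_r)$ times $\sum_{j=0}^{r-1}(j+1)(r-j)$. Both sums equal $\binom{r+2}3$.

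Let $\Lambda_t$ be the lowering operator of $L+tA$, and let $\Lambda'$ be its derivative at $0$. Differentiating $[L+tA,\Lambda_t]=h$ gives $[L,\Lambda']=[\Lambda,A]$. In the $\mathfrak{sl}_2$-module $\End(V)$, the element $A$ has weight $2$ and is killed by $[L,-]$. Therefore
\[[L,[\Lambda,[\Lambda,A]]]=2[\Lambda,A]\qquad\text{and}\qquad w^{-1}Aw=\tfrac12[\Lambda,[\Lambda,A]].\]
Since $[L,-]$ is injective in weight $-2$, we get $\Lambda'=w^{-1}Aw$. By \eqref{metric}, the adjoint of $A$ with respect to $g$ is $A^\dagger=-w^{-1}Aw$. Applying \eqref{first} at $L+tA$ and differentiating, we obtain
\[\frac{d^2}{dt^2}\Big|_{t=0}\log|D(L+tA)|=-\tr(A^\dagger A)\le0.\]

Let $U_0$ be a component of $U$. By (Lim), $D$ vanishes on its boundary. The set of pairs $(a,b)\in U_0\times U_0$ with $[a,b]\subseteq U_0$ is open and non-empty. On such a segment we have $|D|\ge\min(|D(a)|,|D(b)|)$, so the set is also closed in $U_0\times U_0$. Hence it is all of $U_0\times U_0$.
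\end{proof}

\begin{cor}\label{hurwitz}
Suppose that the non-degenerate form on $V$ and the action of $\fra$ depend continuously on $t\in[0,1]$. Let $\calA\subseteq\fra$ be open and convex. Assume that for $t>0$ every element of $\calA$ satisfies $\HR(n)$, and that for $t=0$ some element of $\fra$ satisfies hard Lefschetz. Then for $t=0$ every element of $\calA$ satisfies $\HR(n)$.
\end{cor}
\begin{proof}
Let $L\in\calA$. The polynomial $D_0$ is not zero, so there is $A\in\fra$ with $L\pm A\in\calA$ and $D_0(L\pm A)\ne0$. For $t>0$, Lemma \ref{convex} gives $D_t(L)^2\ge|D_t(L+A)D_t(L-A)|$. Letting $t\to0$ we find $D_0(L)\ne0$, and (Lim) applies.
\end{proof}

\subsection{Degenerating a Product}

The following rescaling is a general form of the limit arguments in \cite[\S4.2]{EW2}. Let $M=ANA'$, where $N$ is polarized and $A,A'$ are products of polarized bimodules, possibly empty. By an \emph{external operator} we mean a sum of multiplications by linear forms in gaps of this product, including the two gaps next to $N$. It makes sense on $AYA'$ for any $Y$ in place of $N$.

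\begin{lemma}\label{degen}
Let $V=\bigoplus_YH_Y(N)\otimes H_Z(AYA')$, where $Y$ runs over the basic bimodules. There are forms $\langle-,-\rangle_t$ on $V$ and, for $f\in\End^2(N)$, operators $f_t$ on $V$, which are polynomial in $t$ and linear in $f$, such that:
\begin{enumerate}[i)]
\item for $t>0$ there is a graded isometry $(V,\langle-,-\rangle_t)\to H_Z(M)$ which carries $f_t+1\otimes L'$ to $t^2f+L'$, for all $f$ and all external operators $L'$;
\item $\langle-,-\rangle_0$ is the orthogonal sum of the tensor product forms, and $f_0=\bigoplus_YH_Y(f)\otimes1$.
\end{enumerate}
The same holds for two distinct factors $N_1,N_2$ of a product, with independent parameters $t_1,t_2$.
\end{lemma}
\begin{proof}
The decomposition $N\cong\bigoplus H_Y(N)\otimes Y$ identifies $V$ with $H_Z(M)$. Let $\gamma_t$ be the automorphism of $N$ which acts by $t^i$ on $H_Y^i(N)\otimes Y$.

A term $u\otimes\varphi$ of $f$ with $\deg\varphi=j$ has $\deg u=2-j$, so it appears in $t^2\gamma_t^{-1}f\gamma_t$ multiplied by $t^j$. The polarization of $N$ pairs $H^i_Y(N)\otimes Y$ with $H^{i'}_{Y'}(N)\otimes Y'$ through maps $Y\to\bbD Y'$ of degree $j=i+i'$. In $\langle\gamma_t-,\gamma_t-\rangle$ this component is also multiplied by $t^j$. In both cases $j\ge0$ by \eqref{homvan}. So both families are polynomial in $t$, and at $t=0$ only the terms with $j=0$ remain.

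Now tensor with $A$ and $A'$ and apply $H_Z$. The isometry in i) is induced by $1\otimes\gamma_t\otimes1$, which commutes with external operators because $\gamma_t$ is a map of bimodules. For two factors use $\gamma_{t_1}$ and $\gamma_{t_2}$ simultaneously.
\end{proof}

\begin{cor}\label{contract}
Suppose that $(B_i,B_{i+1})$ is Hodge, and that $(B_1,\dots,B_{i-1},Y,B_{i+2},\dots,B_m)$ is Hodge for every basic $Y$. Let $\Sigma\subseteq\prod_{j=1}^{m-1}\calA_{I_j}$ be compact. Then, for all sufficiently small $t>0$ and all $(\rho_j)\in\Sigma$, the conclusion of Theorem \ref{hodge} holds for $(\rho_1,\dots,t^2\rho_i,\dots,\rho_{m-1})$.
\end{cor}
\begin{proof}
Apply Lemma \ref{degen} with $N=B_iB_{i+1}$ and $f=\rho_i$. At $t=0$ the condition $\HR(n)$ holds by Lemma \ref{tensor}, since $d(Y)$ cancels when the two indices are added. The condition is open and $\Sigma$ is compact.
\end{proof}

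\subsection{Products of Two Bimodules}

By (Ind), replacing $B_1$ by $\theta_{\es,I_0}B_1$, or $B_2$ by $B_2\theta_{I_2,\es}$ if $I_2\ne\infty$, changes neither the multiplicity spaces, nor their forms, nor $L$, nor $n$. So for $m=2$ we may always assume that $I_0=\es$ and $I_2\in\{\es,\infty\}$. If also $I_1=\es$, then Theorem \ref{hodge} is \cite[Theorem 3.3]{EW2} for $I_2=\es$, and \cite[Theorems 1.3 and 1.4]{EW1} for $I_2=\infty$. We record this:
\begin{enumerate}
\item[(EW)] Every pair $(B_1,B_2)$ with $I_1=\es$ is Hodge.
\end{enumerate}

The next lemma is the singular version of the factorization of the Lefschetz operator in \cite[\S6]{EW1}.

\begin{lemma}\label{factor}
Let $X=B_p$ lie in $\SB\es J$ or in $\SB J\es$, and let $\rho\in\calA_J$ act on $X$ from the side of $J$. There are $\lambda\in\frh^*$, acting from the other side, finitely many basic bimodules $X_i$, and maps $\varphi_i:X\to X_i(1)$ such that:
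\begin{enumerate}[i)]
\item $d(X)-d(X_i)=2a_i+1$ with $a_i\in\bbZ_{\ge0}$;
\item $\rho-\lambda=\sum_i(-1)^{a_i}\varphi_i^*\varphi_i$ in $\End^2(X)$;
\item the differential $X\to{}^1F_p$ factors through $(\varphi_i):X\to\bigoplus_iX_i(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X\in\SB\es J$ and $x=p_-$. We prove the lemma with $\lambda=x(\rho)$ by induction on $\ell(x)$. If $x$ is the identity, then $F_p=X$ and no maps are needed. Otherwise write $x=sx'>x'$. Then $x'$ is minimal in $p'=x'W_J$. Let $\lambda',X_i',\varphi_i',a_i'$ be the data for $X'=B_{p'}$. By (P1) and (EW) there is an isometric embedding $\iota:X\to B_sX'$, and it spans $\Hom(X,B_sX')$.

On $B_s$ the map $m_s^*m_s$ is multiplication by $c_s=\frac12(\alpha_s\otimes1+1\otimes\alpha_s)$, and
\begin{equation}\label{slide}
1\otimes\mu-s(\mu)\otimes1=\mu(\alpha_s^\vee)c_s=\mu\otimes1-1\otimes s(\mu)\qquad\text{for }\mu\in\frh^*.
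\end{equation}
The coroot $(x')^{-1}\alpha_s^\vee$ is positive, and it is not a coroot of $W_J$ because $p\ne p'$. Hence $c:=\lambda'(\alpha_s^\vee)>0$. Put $\psi=\sqrt c\,(m_s\otimes1)\iota$ and $\psi_i=(1\otimes\varphi_i')\iota$. From ii) for $X'$ and \eqref{slide} we get
\[\rho-\lambda=\psi^*\psi+\sum_i(-1)^{a_i'}\psi_i^*\psi_i.\]
By Lemma \ref{restrict}, $F_p$ is the minimal complex of $F_sF_{p'}$. In degree $0$ its inclusion as a summand is a multiple of $\iota$. So the differential $X\to{}^1F_p$ factors through the map with components $\psi$ and $\psi_i$.

We take $\psi:X\to X'(1)$ as one of our maps, with $a=0$. For $\psi_i:X\to B_sX_i'(1)$ there are two cases, by (P1).

Suppose that $B_sX_i'$ is perverse. By (EW) it is an orthogonal sum of basic bimodules $X''$ whose forms are multiplied by $(-1)^b$, where $b=(1+d(X_i')-d(X''))/2\in\bbZ_{\ge0}$. We replace $\psi_i$ by its components. They appear with the right signs, because $d(X)-d(X'')=2(a_i'+b)+1$.

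Otherwise $B_sX_i'(1)\cong X_i'(2)\oplus X_i'$. Since $X\not\cong X_i'$, the image of $\psi_i$ lies in $X_i'(2)$ by \eqref{homvan}. Then $\psi_i^*\psi_i$ factors through a degree $0$ map $X_i'(2)\to X_i'$, so it vanishes. Moreover $\Hom(X_i'(2),{}^1F_p)=0$ by (P2). Thus $\psi_i$ can be discarded without affecting ii) or iii).

For $X\in\SB J\es$ the proof is the same, with $x=x's$, $\lambda=x^{-1}(\rho)$, $\iota:X\to X'B_s$ and the second equality in \eqref{slide}.
\end{proof}

\begin{lemma}\label{two}
Every pair $(X,Y)$ of composable basic bimodules is Hodge.
\end{lemma}
\begin{proof}
We may assume that $X=B_p\in\SB\es J$, and that $Y=B_q\in\SB J\es$ or $Y=R^J\in\SB J\infty$. We use induction on $d(X)+d(Y)$. Let $V=H_Z(XY)$, let $L$ be given by $\rho\in\calA_J$, and let $n=d(X)+d(Y)-d(Z)$.

\emph{Hard Lefschetz.} Let $k\ge1$ and $x\in V^{-k}$ with $L^kx=0$. It suffices to show that $x=0$. Take $\varphi_i:X\to X_i(1)$ as in Lemma \ref{factor}, and put $x_i=(\varphi_i\otimes1)x\in H_Z(X_iY)^{-k+1}$. The maps $\varphi_i\otimes1$ commute with $L$, so $x_i$ is primitive. Since $\lambda$ acts by zero on $V$, we have
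\[0=\langle x,L^kx\rangle=\sum_i(-1)^{a_i}\langle x_i,L^{k-1}x_i\rangle.\]
By induction $L$ satisfies $\HR(n-2a_i-1)$ on $H_Z(X_iY)$. If $x_i\ne0$, it follows that $k\equiv n$ modulo $2$ and that the $i$-th summand is non-zero of sign $(-1)^{(n-k)/2}$. This sign does not depend on $i$, so all $x_i$ vanish.

If $Y=R^J\in\SB J\infty$, Lemma \ref{factor} iii) now shows that $x$ lies in the degree $0$ cohomology of $\bbR\otimes_RF_p$. As a complex of left modules, $F_p$ is homotopy equivalent to $R(-\ell(p_-))$. So this cohomology has no elements of negative degree, and $x=0$.

If $Y=B_q$, the same argument shows that $x$ is also killed by the maps which Lemma \ref{factor} attaches to $Y$. Hence $x$ lies in the degree $0$ cohomology of $H_Z(F_pF_q)$. By Lemma \ref{restrict} i) and (P3),
\[F_pF_q\cong F_{p_-}\theta_{\es,J}\theta_{J,\es}F_{q_-}=F_{p_-}B_{w_J}F_{q_-}\in{}^p\calK^{\ge0}.\]
So this cohomology is a subquotient of a sum of spaces $H_Z(B_z(j))$ with $j\le0$. These vanish in negative degrees, and again $x=0$.

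\emph{Hodge--Riemann.} Let $N=\theta_{J,\es}\theta_{\es,J}=R(\ell(J))$ and $\mu\in\calA_\es$. The bimodule $N$ is a sum of shifts of $R^J$, with multiplicity space $C=\bbR\otimes_{R^J}R(\ell(J))$. On $C$ the operator $\mu$ satisfies $\HR(\ell(J))$, by (EW) for the pair formed by $\theta_{J,\es}$ and $R\in\SB\es\infty$.

By (Ind), $XNY=(X\theta_{J,\es})(\theta_{\es,J}Y)$ is a product over $R$ of two basic bimodules. For $t>0$ we have $\rho+t^2\mu\in\calA_\es$, so this operator satisfies $\HR(n+\ell(J))$ on $H_Z(XNY)$ by (EW). Since $\rho$ is $W_J$-invariant, we can regard it as external to $N$. By Lemma \ref{degen}, the limit as $t\to0$ is the operator $\mu\otimes1+1\otimes L$ on $C\otimes V$. It satisfies hard Lefschetz by the first part, hence $\HR(n+\ell(J))$ by (Lim). By Lemma \ref{tensor}, $L$ satisfies $\HR(n)$ on $V$.
\end{proof}

\subsection{Products of Arbitrary Length}

\begin{lemma}\label{glue}
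Let $m\ge4$. Suppose that the sequences
\[(Y,B_3,\dots,B_m),\qquad(B_1,\dots,B_{m-2},Y'),\qquad(Y,B_3,\dots,B_{m-2},Y')\]
are Hodge for all basic $Y\in\SB{I_0}{I_2}$ and $Y'\in\SB{I_{m-2}}{I_m}$. Then $(B_1,\dots,B_m)$ is Hodge.
\end{lemma}
\begin{proof}
Fix $Z$. The space $\fra=\prod_{i=1}^{m-1}(\frh^*)^{W_{I_i}}$ acts on $H_Z(B_1\cdots B_m)$ by commuting self-adjoint operators. Let $U$ be the locus where $\HR(n)$ holds, and let $\calA=\prod_i\calA_{I_i}$. We write elements of $\fra$ as $(a,b,c)$, where $a$ is the first component, $c$ is the last, and $b$ collects the others.

Fix $(a_0,b_0,c_0)\in\calA$. Apply Lemma \ref{degen} to the two factors $B_1B_2$ and $B_{m-1}B_m$. At $t_1=t_2=0$ we obtain
\[\bigoplus_{Y,Y'}H_Y(B_1B_2)\otimes H_{Y'}(B_{m-1}B_m)\otimes H_Z(YB_3\cdots B_{m-2}Y').\]
Here $\HR(n)$ holds by Lemma \ref{two}, the third hypothesis and Lemma \ref{tensor}. So there is $\delta>0$ such that $(t_1^2a_0,b_0,t_2^2c_0)\in U$ for all $t_1,t_2\in(0,\delta]$. These points lie in a single component $U_0$ of $U$.

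Now let $(a,b,c)\in\calA$ be arbitrary. Apply Corollary \ref{contract} with $i=1$ to the segment from $(a_0,b_0,\delta^2c_0)$ to $(a_0,b,2c)$. For small $t$ the rescaled segment lies in $U$ and has an endpoint in $U_0$. Hence $(t^2a_0,b,2c)\in U_0$, and so $(0,b,2c)\in\overline{U_0}$. In the same way, with $i=m-1$, we get $(2a,b,0)\in\overline{U_0}$.

By Lemma \ref{convex} the set $U_0$ is convex, so the midpoint $(a,b,c)$ lies in $\overline{U_0}$. Thus the open set $\calA$ is contained in the interior of $\overline{U_0}$. This interior is $U_0$, because $U_0$ is open and convex.
\end{proof}

\begin{lemma}\label{three}
Every triple $(X,B,X')$ of composable basic bimodules is Hodge.
\end{lemma}
\begin{proof}
Call a basic bimodule $B$ \emph{good} if $(X,B,X')$ is Hodge for all $X$ and $X'$.

We first show that $\theta_{I,J}$ is good. Let $\rho_1\in\calA_I$ and $\rho_2\in\calA_J$. If $I\subseteq J$, then $\theta_{I,J}X'$ is basic by (Ind), and $\rho_2$ acts in the same way on the two sides of $\theta_{I,J}$. So $L$ is the operator given by $\rho_1+\rho_2\in\calA_I$ for the pair $(X,\theta_{I,J}X')$. Similarly, if $I\supseteq J$, then $L$ is given by $\rho_1+\rho_2\in\calA_J$ for the pair $(X\theta_{I,J},X')$. In both cases $n$ is unchanged, and Lemma \ref{two} applies.

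Next let $B'$ and $B''$ be good. We claim that every basic $Y$ with $H_Y(B'B'')\ne0$ is good. By Lemmas \ref{two} and \ref{glue}, the sequence $(X,B',B'',X')$ is Hodge. Apply Lemma \ref{degen} with $N=B'B''$. For $t>0$, every ample triple $(\rho_1,\rho_2,\rho_3)$ satisfies $\HR(n)$ in the resulting family. At $t=0$ it acts on the orthogonal sum
\[\bigoplus_YH_Y(B'B'')\otimes H_Z(XYX'),\]
with $\rho_2$ acting on the first factors and $(\rho_1,\rho_3)$ on the second ones.

On the first factors the Hodge--Riemann relations hold by Lemma \ref{two}. On the finitely many second factors they hold once $\rho_1$ is rescaled to be small enough, by Lemma \ref{two} and Corollary \ref{contract}. Hence some triple satisfies hard Lefschetz at $t=0$. By Corollary \ref{hurwitz}, every ample triple satisfies $\HR(n)$ at $t=0$, and therefore on each summand. Cancelling the first factor by Lemma \ref{tensor} proves the claim.

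Every $B_p$ is, up to shift, a summand of a product of bimodules $\theta_{I,J}$. By the claim and induction on the length of this product, it is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
The cases $m=2$ and $m=3$ are Lemmas \ref{two} and \ref{three}. For $m\ge4$ use Lemma \ref{glue} and induction on $m$.
\end{proof}

We end with three special cases. The first, in which all $I_i$ are empty, is \cite[Conjecture 3.4]{EW2}, in the stronger form with independent weights proposed there.

\begin{cor}
Let $x_1,\dots,x_m,z\in W$ and let $\rho_1,\dots,\rho_{m-1}\in\frh^*$ be dominant regular. The sum of the multiplications by $\rho_i$ in the $i$-th gap satisfies $\HR(\sum_i\ell(x_i)-\ell(z))$ on $H_{B_z}(B_{x_1}\cdots B_{x_m})$.
\end{cor}

The second is obtained by appending the factor $R^{I_m}\in\SB{I_m}\infty$. For $m=1$ and $I_0=\es$ it is the Hodge theory of \cite[\S5]{Pat}. It also applies to the Bott--Samelson module of any word, reduced or not.

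\begin{cor}
Let $p_i\in W_{I_{i-1}}\backslash W/W_{I_i}$ and $\rho_i\in\calA_{I_i}$ for $1\le i\le m$. The sum of the right multiplications by $\rho_i$ on the $i$-th factor satisfies $\HR(\sum_id(p_i))$ on $\bbR\otimes_{R^{I_0}}B_{p_1}\cdots B_{p_m}$.
\end{cor}

\begin{cor}
The structure constants $\mu_{p,q}^r$ of the Schur algebroid are sums of quantum numbers $[k]=v^{1-k}+v^{3-k}+\dots+v^{k-1}$, with $k\ge1$.
\end{cor}
\begin{proof}
By Theorem \ref{SW} ii), $B_{p_+}B_{q_+}$ is a sum of shifts of $\theta_{\es,I}B_pB_q\theta_{K,\es}$ with graded multiplicity $\pi(J)$. By \eqref{schur} and Soergel's conjecture, $\mu_{p,q}^r$ is the graded dimension of $H_{B_r}(B_pB_q)$. This space satisfies hard Lefschetz.
\end{proof}

The unimodality theorem of \cite{EW2} gives this property for $\pi(J)\mu_{p,q}^r$. That is a weaker condition, as the identity $[2](v^{-2}+v^2)=[4]$ shows.

\end{document}
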